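# The Berezin–Li–Yau and Kröger inequalities below exponent one, and the limit shape of optimal domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension we prove the semiclassical inequalities of Berezin–Li–Yau and Kröger for a range of Riesz exponents below one, on arbitrary open sets of finite measure and with a remainder of the sharp order. We then prove that the sets of unit volume maximizing the Dirichlet Riesz means, or minimizing the sum of the first $k$ Dirichlet eigenvalues, converge to a ball in the high-energy limit. No convexity or boundary regularity is assumed.

## 1. Introduction

Throughout, $d\ge2$ and $\Omega\subset\mathbb R^d$ is open with $0<|\Omega|<\infty$. Let $H^{\rm D}_\Omega$ and $H^{\rm N}_\Omega$ be the Dirichlet and Neumann Laplacians. For $\sharp\in\{{\rm D},{\rm N}\}$ let $N^\sharp(E)$ be the rank of $1_{[0,E)}(H^\sharp_\Omega)$. For $\gamma>0$ put
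$$\mathcal R^\sharp_\gamma(\Omega,\lambda)=\operatorname{Tr}(\lambda-H_\Omega^\sharp)_+^\gamma=\gamma\int_0^\lambda(\lambda-E)^{\gamma-1}N^\sharp(E)\,dE ,$$
which may be infinite in the Neumann case. With $L_{\gamma,d}=(4\pi)^{-d/2}\Gamma(\gamma+1)/\Gamma(\gamma+1+d/2)$, define the deficits
$$\mathcal D^{\rm D}_\gamma=L_{\gamma,d}|\Omega|\lambda^{\gamma+d/2}-\mathcal R^{\rm D}_\gamma,\qquad \mathcal D^{\rm N}_\gamma=\mathcal R^{\rm N}_\gamma-L_{\gamma,d}|\Omega|\lambda^{\gamma+d/2}.$$
Pólya's conjecture is equivalent to $\mathcal D^\sharp_\gamma\ge0$ for all $\gamma>0$.

### Previous results

*The exponent.* For $\gamma\ge1$, the inequality $\mathcal D_\gamma^\sharp\ge0$ is due to Berezin [1], Li–Yau [2] and Kröger [3]. Pólya's conjecture is known for special sets, such as tiling domains and balls; see [4] and its references. Frank and Larson [6] reached some exponents $\gamma<1$ for convex sets. To my knowledge, no exponent below one was known for general sets in any dimension $d\ge2$.

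*The remainder.* For Lipschitz sets the deficit has order $\lambda^{\gamma+(d-1)/2}$ [5], which corresponds to $k^{1+1/d}$ for sums of $k$ eigenvalues. Lower bounds of this order were known for convex sets [6] and, in the Dirichlet case, for $\gamma\ge3/2$ [10]. For $\gamma=1$ and general sets, Melas [9] obtained a correction of order $k$ involving the moment of inertia. The known corrections depending only on the volume are of order $k$ for the Dirichlet problem on bounded sets (Wang–Xie [11]), and exponentially small for both problems on all sets (Frank–Larson–Pfeiffer [8]).

*Optimal shapes.* Frank and Larson [5, 7], following Larson [12], ask whether the optimizers of $\mathcal R^\sharp_\gamma(\cdot,\lambda)$ among open sets of unit volume converge to a ball as $\lambda\to\infty$. This was known within the classes of convex sets and of disjoint unions of convex sets. The unrestricted question is stated as open in [7]. For eigenvalue sums under a volume constraint, Freitas [13] found the leading term of the minimum.

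### New results

**Theorem 1.** *There is $\gamma_d\in(0,1)$ such that for every $\gamma\ge\gamma_d$, every $\Omega$, every $\lambda>0$ and both boundary conditions,*
$$\mathcal D^\sharp_\gamma(\Omega,\lambda)\ \ge\ c_{\gamma,d}\,\frac{|\Omega|\lambda^{\gamma+d/2}}{1+|\Omega|^{1/d}\sqrt\lambda},\qquad c_{\gamma,d}>0 .$$

Let $\gamma_d^*$ be the infimum of the $\gamma>0$ for which $\mathcal D^{\rm D}_\gamma\ge0$ for all $\Omega$ and $\lambda$. Theorem 1 gives $\gamma_d^*<1$. Define the heat loss
$$Q_\Omega(t)=\langle 1_\Omega,(1-e^{-tH^{\rm D}_\Omega})1_\Omega\rangle .$$

**Theorem 2.** *For every $\gamma>0$ we have $|\mathcal D^{\rm D}_\gamma(\Omega,\lambda)|\le C_{\gamma,d}\,\lambda^{\gamma+d/2}Q_\Omega(1/\lambda)$. If $\gamma>\gamma_d^*$, then also $\mathcal D^{\rm D}_\gamma(\Omega,\lambda)\ge c_{\gamma,d}\,\lambda^{\gamma+d/2}Q_\Omega(1/\lambda)$.*

Let $\mathbb B$ be a ball of unit volume and $\kappa$ its perimeter. Put $\mathcal A(\Omega)=\inf_x|\Omega\triangle(\mathbb B+x)|$ and $M_\gamma(\lambda)=\sup_{|\Omega|=1}\mathcal R_\gamma^{\rm D}(\Omega,\lambda)$. Call a sequence $(\Omega_n,\lambda_n)$ *almost maximizing* if $|\Omega_n|=1$, $\lambda_n\to\infty$ and
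$$\mathcal R^{\rm D}_\gamma(\Omega_n,\lambda_n)=M_\gamma(\lambda_n)-o(\lambda_n^{\gamma+(d-1)/2}).$$

**Theorem 3.**

(a) *Let $\gamma>\gamma_d^*$; this includes all $\gamma\ge1$. Then $\mathcal A(\Omega_n)\to0$ for every almost maximizing sequence. Moreover*
$$M_\gamma(\lambda)=L_{\gamma,d}\lambda^{\gamma+d/2}-(\sigma_\gamma\kappa+o(1))\lambda^{\gamma+(d-1)/2}$$
*for a constant $\sigma_\gamma\in(0,\frac14L_{\gamma,d-1}]$. If $\gamma\ge3/2$, then $\sigma_\gamma=\frac14L_{\gamma,d-1}$.*

(b) *If $0<\gamma<\gamma_d^*$, no almost maximizing sequence satisfies $\mathcal A(\Omega_n)\to0$.*

Thus convergence to a ball for all $\gamma>0$ is equivalent to the Dirichlet Pólya conjecture.

**Corollary 4.** *Let $S_k(\Omega)$ be the sum of the first $k$ Dirichlet eigenvalues, and let $\Lambda_k=(k/L_{0,d})^{2/d}$. If $|\Omega|=1$, then $S_k(\Omega)\ge\frac d{d+2}k\Lambda_k+c_dk^{1+1/d}$ for all $k$. Moreover*
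$$\inf_{|\Omega|=1}S_k(\Omega)=\tfrac d{d+2}k\Lambda_k+(\sigma_1\kappa+o(1))\Lambda_k^{(d+1)/2}.$$
*If sets $\Omega_k$ of unit volume attain the infimum up to $o(k^{1+1/d})$, then $\mathcal A(\Omega_k)\to0$.*

We do not compute $\gamma_d$, and Pólya's conjecture itself is not proved. The Neumann shape problem and the value of $\sigma_\gamma$ for $\gamma<3/2$ are also left open.

### Method

The starting point is the idea of Kovařík, Ruszkowski and Weidl [14] for the Heisenberg Laplacian. They keep the defect in Bessel's inequality that Berezin's proof discards. They bound it from below, without a Hardy inequality, using the fact that low-energy eigenfunctions cannot reproduce a free wave near the boundary.

We replace their boundary layer by the heat loss and also keep the high-frequency remainder (both remainders appear in the identities of [8]). This determines the Dirichlet deficit at $\gamma=1$ up to constants. A resolvent estimate, related in spirit to Frank–Pushnitski [15], shows that the same quantity controls the dependence on $\gamma$. The plan of lowering $\gamma$ by combining an improved inequality with a uniform remainder bound comes from the convex case [6]. Theorem 3 uses the blow-up method of Fonseca–Müller and the concentration-compactness method of Lions.

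## 2. The deficit at exponent one

Functions and operators on $\Omega$ are extended by zero, $H_0=-\Delta$ on $\mathbb R^d$, and the Fourier transform is unitary. Constants $c,C>0$ never depend on $\Omega$. Write $Q=Q(\Omega)=Q_\Omega(1)$. Scaling gives
$$\mathcal D^\sharp_\gamma(\Omega,\lambda)=\lambda^\gamma\mathcal D^\sharp_\gamma(\sqrt\lambda\,\Omega,1),\qquad Q(\sqrt\lambda\,\Omega)=\lambda^{d/2}Q_\Omega(1/\lambda).\tag{1}$$
For $0<\beta<\gamma$ we have the Aizenman–Lieb identity
$$\mathcal D^\sharp_\gamma(\Omega,1)=c_{\beta,\gamma}\int_0^1(1-E)^{\gamma-\beta-1}\mathcal D^\sharp_\beta(\Omega,E)\,dE .\tag{2}$$

Let $0\le p_t^\Omega(x,y)\le p_t(x-y)$ be the Dirichlet and free heat kernels, and let $u_\Omega=e^{-H^{\rm D}_\Omega}1_\Omega$. Then $0\le u_\Omega\le1$, the function $u_\Omega$ increases with $\Omega$, and $Q=\int_\Omega(1-u_\Omega)$. For $0<t\le2$,
$$0\le p_t(0)-p_t^\Omega(x,x)=\int\big(p_{t/2}(x-y)^2-p^\Omega_{t/2}(x,y)^2\big)dy\le2p_{t/2}(0)\,(1-u_\Omega(x)).\tag{3}$$
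Since $1-e^{-E}\le\min(1,E)$,
$$Q\le2\|1_\Omega-v\|_2^2+2\|\nabla v\|_2^2\qquad\text{for all }v\in H^1_0(\Omega).\tag{4}$$

Put $\tau(y)=|\Omega\triangle(\Omega+y)|=\int|e^{iy\cdot\xi}-1|^2|\hat1_\Omega(\xi)|^2d\xi$ and
$$q(t)=\int(1-e^{-t|\xi|^2})|\hat 1_\Omega|^2d\xi=\tfrac12\int p_t(y)\tau(y)\,dy,\qquad P=q(1).$$

**Lemma 5.** *We have $P\le Q$, $\ \tau(y)\le C(1+|y|^2)P$, and*
$$\frac{|\Omega|}{2(1+|\Omega|^{1/d})}\le P\le72\int_{|\xi|>3}|\hat1_\Omega|^2d\xi .$$

*Proof.* The first claim follows from $p_1^\Omega\le p_1$. The second follows from $\min(1,E)\le2(1-e^{-E})$, which also gives
$$\int_{|\xi|\le3}|\xi|^2|\hat1_\Omega|^2d\xi\le18P.\tag{5}$$
For $n\in\mathbb N$ the triangle inequality gives $\tau(ny)\le n\tau(y)$, so $q(n^2t)\le nq(t)$. By (5),
$$P\le36\,q(36^{-2})\le\tfrac12P+36\int_{|\xi|>3}|\hat1_\Omega|^2d\xi.$$
Finally, for $n=\lceil|\Omega|^{1/d}\rceil$ we have $nP\ge q(n^2)\ge|\Omega|-(4\pi n^2)^{-d/2}|\Omega|^2\ge|\Omega|/2$. ∎

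**Proposition 6.** *We have $\mathcal D_1^{\rm D}(\Omega,1)\ge cQ$ and $\mathcal D_1^{\rm N}(\Omega,1)\ge cP$.*

*Proof. Dirichlet case.* Let $\varphi_\xi=1_\Omega e^{i\xi\cdot x}$ and $\Gamma=1_{[0,1)}(H^{\rm D}_\Omega)$. By Plancherel, $(2\pi)^d\mathcal R^{\rm D}_1=\int(1-|\xi|^2)\|\Gamma\varphi_\xi\|_2^2\,d\xi$. Hence
$$(2\pi)^d\mathcal D^{\rm D}_1=\int_{|\xi|<1}(1-|\xi|^2)\|\varphi_\xi-\Gamma\varphi_\xi\|_2^2\,d\xi+\int_{|\eta|>1}(|\eta|^2-1)\|\Gamma\varphi_\eta\|_2^2\,d\eta.\tag{6}$$
Set
$$v_\xi=e^{-i\xi\cdot x}\,\Gamma\varphi_\xi\in H_0^1(\Omega),\qquad I(v)=\|1_\Omega-v\|_2^2+\int_{|k|>3}|k|^2|\hat v(k)|^2dk .$$
Then $\hat v_\xi(k)=(2\pi)^{-d/2}\langle\varphi_{\xi+k},\Gamma\varphi_\xi\rangle$. If $|\xi|<\frac12$ and $|k|>3$, then $\eta=\xi+k$ satisfies $|k|^2\le2(|\eta|^2-1)$. Also $\int|\langle\varphi_\eta,\Gamma\varphi_\xi\rangle|^2d\xi=(2\pi)^d\|\Gamma\varphi_\eta\|_2^2$. So (6) gives
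$$\int_{|\xi|<1/2}I(v_\xi)\,d\xi\le2(2\pi)^d\mathcal D_1^{\rm D}.$$
Therefore some $v\in H_0^1(\Omega)$ has $I(v)\le C\mathcal D^{\rm D}_1$. Lemma 5 gives $P\le144\,I(v)$. By (5),
$$\|\nabla v\|_2^2\le I(v)+36P+18\|1_\Omega-v\|_2^2\le CI(v).$$
Now (4) gives $Q\le C\mathcal D_1^{\rm D}$.

*Neumann case.* We may assume that $X=(1-H^{\rm N}_\Omega)_+$ is trace class. For $v\in H^1(\Omega)$,
$$\langle v,Xv\rangle\ge\int_\Omega(|v|^2-|\nabla v|^2).\tag{7}$$
Let $\Pi=1_{[0,1)}(H_0)$, with kernel $j(x-y)$, and put $w=j^2-|\nabla j|^2\in L^1(\mathbb R^d)$. Applying (7) to $\varphi_\xi$ gives $\operatorname{Tr}\Pi X\Pi\ge L_{1,d}|\Omega|$. Write $S_1$ and $S_2$ for the trace and Hilbert–Schmidt classes. Since $1_{\Omega^c}X^{1/2}=0$,
$$\mathcal D_1^{\rm N}\ge\|(1-\Pi)X^{1/2}\|_{S_2}^2\ge\|1_{\Omega^c}\Pi X^{1/2}\|_{S_2}^2=\int_{\Omega^c}\langle j(\cdot-x),Xj(\cdot-x)\rangle\,dx .$$
Let $\tilde w(k)=\int w(x)e^{-ik\cdot x}dx$. By (7),
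$$\mathcal D_1^{\rm N}\ge\int_{\Omega^c}\int_\Omega w(y-x)\,dy\,dx=\int(\tilde w(0)-\tilde w(k))\,|\hat1_\Omega(k)|^2dk .$$

Let $r=|k|$. The lens $\{|\xi|<1,\ |\xi-k|<1\}$ has centroid $k/2$. Denote its volume by $V(r)$, and the integral of $1-|\xi|^2$ over it by $J(r)$. Then
$$(2\pi)^d\tilde w(k)=\int_{\rm lens}\big(1-\xi\cdot(\xi-k)\big)d\xi=J(r)+\tfrac12r^2V(r).$$
Differentiating $J(r)=\int_{|\zeta|<1}(1-|\zeta+k|^2)_+d\zeta$ gives $J'=-rV$. Hence $(J+\frac12r^2V)'=\frac12r^2V'\le0$. Thus $\tilde w\le\tilde w(0)=L_{1,d}$, and $\tilde w(k)=0$ for $|k|\ge2$. Lemma 5 yields $\mathcal D_1^{\rm N}\ge L_{1,d}P/72$. ∎

## 3. A remainder estimate for arbitrary open sets

We treat two cases together. Each consists of a function $a$ on $[-\frac12,\infty)$, a trace class operator $B$ on $L^2(\Omega)$, and a number $\Theta$.

* **Case I:** $a(E)=e^{-E}$, $\ B=e^{-H^{\rm D}_\Omega}$, $\ \Theta=Q$.
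* **Case II:** $a(E)=\chi(E)/(1+E)$, $\ B=1_\Omega\, a(H_0)1_\Omega$, $\ \Theta=P$. Here $\chi$ is a fixed smooth nonincreasing function, equal to $1$ for $E\le4$ and to $0$ for $E\ge5$.

On $L^2(\mathbb R^d)$ put
$$A_0=a(H_0),\qquad A=B\oplus1_{\Omega^c}A_01_{\Omega^c},\qquad W=A_0-A.$$
The operator $A_0$ is convolution with a Schwartz function $\alpha$, and
$$|W(x,y)|\le|\alpha(x-y)|,\qquad\iint|W(x,y)|\,dx\,dy\le C\Theta,\qquad\int_\Omega|W(x,x)|\,dx\le C\Theta.\tag{8}$$
Indeed, in Case I the kernel is nonnegative, vanishes on $\Omega^c\times\Omega^c$, and has integral $Q$ over $\Omega\times\mathbb R^d$. Its diagonal is bounded by (3). In Case II the kernel vanishes on $\Omega\times\Omega$, and $\iint|W|=\int|\alpha|\tau\le CP$.

**Lemma 7.** *Let $z=t+i\eta$ with $a(2)\le t\le a(-\frac12)$ and $0<|\eta|\le1$. Put $\ell=1+|\log|\eta||$, $G=(A-z)^{-1}$ and $G_0=(A_0-z)^{-1}$. For every measurable function $\phi$ with $|\phi|\le1_\Omega$,*
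$$|\operatorname{Tr}\phi\,(G-G_0)1_\Omega|\le C\Theta\,\ell/|\eta| .$$

*Proof.* For $|\xi|\ge2$ we have $|a(|\xi|^2)-z|\ge a(2)-a(4)>0$. On $[0,4]$ we have $a'\le-c$, and $E^{d/2-1}$ is bounded. Hence
$$\int_{|\xi|\le2}\frac{d\xi}{|a(|\xi|^2)-z|}\le C\ell,\qquad\int_{|\xi|\le2}\frac{d\xi}{|a(|\xi|^2)-z|^2}\le\frac C{|\eta|}.\tag{9}$$
If $Y$ is a bounded convolution operator with kernel $y\in L^2$, then
$$\|YWY\|_{S_1}\le C\Theta\|y\|_2^2,\qquad\|WY\|_{S_2}^2\le C\Theta\|y\|_2^2,\qquad\|W\|_{S_2}^2\le C\Theta.\tag{10}$$
For the first bound, write $YWY$ as the integral, against the kernel of $W$, of rank-one operators of norm $\|y\|_2^2$. For the second, apply Young's inequality to each row and use $\int\|W(x,\cdot)\|_1^2\,dx\le\|\alpha\|_1\iint|W|$. The third is immediate from (8).

*Step 1: terms beyond first order.* Let $M=|A_0-z|^{-1/2}$ and $K=MWM$. Write $M=M_1+M_2$ with $M_1=M1_{[0,4]}(H_0)$, so that $\|M_2\|\le C$. By (9) and (10), the operators $K'=M_1WM_1$ and $K''=K-K'$ satisfy
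$$\|K'\|_{S_1}+\|K''\|_{S_2}^2\le C\Theta\ell .$$
Let $k_j$ be the eigenvalues of the compact self-adjoint operator $K$. Let $k_j'$ and $k_j''$ be the diagonal entries of $K'$ and $K''$ in an eigenbasis of $K$. Then $\min(|k_j|,k_j^2)\le2|k_j'|+4|k_j''|^2$, so
$$\Sigma:=\sum_j\min(|k_j|,k_j^2)\le C\Theta\ell .$$
Split $K=K_b+K_s$ according to whether $|k_j|>\frac12$ or $|k_j|\le\frac12$. Then
$$\operatorname{rank}K_b\le4\Sigma,\qquad\|K_b\|_{S_1}\le2\Sigma,\qquad\|K_s\|\le\tfrac12,\qquad\|K_s\|_{S_2}^2\le\Sigma .$$

The operator $U=M^2(A_0-z)$ is unitary, $\|M\|^2\le1/|\eta|$, and $G=M(U-K)^{-1}M$. Put $G_s=M(U-K_s)^{-1}M$. Then $G-G_s$ has rank at most $4\Sigma$ and norm at most $3/|\eta|$. The resolvent identity gives
$$G_s=G_0+G_0WG_0-MU^*K_bU^*M+MU^*K_s(U-K_s)^{-1}K_sU^*M .$$
Consequently
$$\|G-G_0-G_0WG_0\|_{S_1}\le16\,\Sigma/|\eta|\le C\Theta\ell/|\eta| .$$

*Step 2: the first-order term.* Write $G_0=-z^{-1}+Y$ with $Y=z^{-1}A_0G_0$. By (9) and the decay of $a$, the kernel of $Y$ satisfies $\|y\|_\infty\le C\ell$ and $\|y\|_2^2\le C/|\eta|$. We have
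$$G_0WG_0=z^{-2}W-z^{-1}(YW+WY)+YWY.$$
Each term is trace class after compression to $\Omega$, because $1_\Omega W1_\Omega=1_\Omega A_01_\Omega-B$ is in $S_1$, while $1_\Omega Y$, $Y1_\Omega$ and $W$ are in $S_2$. By (8) and (10), the traces of the three terms against $\phi$ are bounded by $C\Theta$, $C\Theta\ell$ and $C\Theta/|\eta|$ respectively. ∎

In Case I, let $E_j$ and $v_j$ be the Dirichlet eigenvalues and normalized eigenfunctions. In Case II, write the eigenvalues of $B$ above $a(2)$ as $a(E_j)$, with $E_j\in[0,2)$ and normalized eigenfunctions $v_j$. In that case we consider only functions $f$ vanishing on $[2,\infty)$. Define
$$e_{f,\Omega}(x)=\frac{1_\Omega(x)}{(2\pi)^d}\int f(|\xi|^2)\,d\xi-\sum_jf(E_j)|v_j(x)|^2,\qquad[f]=\sup_\Omega\frac{\|e_{f,\Omega}\|_{L^1}}{\Theta}.$$
The seminorm $[f]$ depends only on the restriction of $f$ to $[0,\infty)$.

**Proposition 8.**

(a) *Let $0<\delta\le1$. Suppose $f\in C^2(\mathbb R)$ is supported in an interval of length at most $3\delta$ inside $(-\infty,2)$, and $|f^{(i)}|\le\delta^{-i}$ for $i=0,1,2$. Then $[f]\le C(1+|\log\delta|)$.*

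(b) *For $\gamma>0$ and $\frac12\le\lambda\le\frac32$, let $f_{\gamma,\lambda}(E)=(\lambda-E)_+^\gamma$. Then $[f_{\gamma,\lambda}]<\infty$. With respect to $[\,\cdot\,]$, the function $f_{\gamma,\lambda}$ depends continuously on $(\gamma,\lambda)$ and is a limit of $C_c^\infty$ functions.*

(c) *In Case I, $[f]\le C\max_{i\le2}\sup_{E\ge0}(1+E)^{d/2+3}|f^{(i)}(E)|$ for $f\in C^2[0,\infty)$.*

*Proof.* (a) After multiplying by a fixed cutoff, we may assume $\operatorname{supp}f\subset(-\frac12,2)$. Let $h=f\circ a^{-1}$ on $(a(2),a(-\frac12))$, and $h=0$ elsewhere. For $|\phi|\le1_\Omega$,
$$\int\phi\,e_{f,\Omega}=\operatorname{Tr}\phi\,(h(A_0)-h(A))1_\Omega.$$
Fix $\chi_0\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. The extension $\tilde h(t+i\eta)=(h(t)+i\eta h'(t))\chi_0(\eta/\delta)$ satisfies $|\bar\partial\tilde h|\le C|\eta|\delta^{-2}$. It is supported where $|\eta|\le\delta$ and $t$ lies in an interval of length $C\delta$.

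We use the Helffer–Sjöstrand formula $h(A)=\pi^{-1}\iint\bar\partial\tilde h(z)\,(A-z)^{-1}dt\,d\eta$. Trace and integral may be interchanged, because
$$1_\Omega(G-G_0)1_\Omega=z^{-1}B(B-z)^{-1}-1_\Omega Y1_\Omega$$
has trace norm $O(1/|\eta|)$ for fixed $\Omega$. Lemma 7 gives
$$\Big|\int\phi\,e_{f,\Omega}\Big|\le\frac{C\Theta}{\delta}\int_0^\delta(1+|\log\eta|)\,d\eta\le C\Theta(1+|\log\delta|).$$

(b) Choose $\vartheta\in C_c^\infty(0,3)$ with $\vartheta\ge0$ and $\sum_{j\ge0}\vartheta(2^js)=1$ for $0<s\le\frac32$. On $[0,\infty)$ we have $f_{\gamma,\lambda}=\sum_jf_j$, where $f_j(E)=f_{\gamma,\lambda}(E)\,\vartheta(2^j(\lambda-E))$. By (a),
$$[f_j]\le C(1+j)2^{-j\gamma},$$
locally uniformly in $(\gamma,\lambda)$. Each $f_j$ depends continuously on $(\gamma,\lambda)$ in $C^2$, and hence in $[\,\cdot\,]$. All the claims follow.

(c) Split $f$ smoothly into a piece supported in $[0,1]$ and pieces $f_\Lambda$ supported in $[\Lambda/4,\Lambda]$, for $\Lambda=2,4,8,\dots$. The first piece, extended to a $C^2$ function on $\mathbb R$, is covered by (a). For the others, scaling, (a) and (1) give
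$$\|e_{f_\Lambda,\Omega}\|_1=\|e_{f_\Lambda(\Lambda\cdot),\sqrt\Lambda\,\Omega}\|_1\le C\Lambda^{2+d/2}\|f_\Lambda\|_{C^2}\,Q(\Omega).$$
Now sum over $\Lambda$. ∎

## 4. Proofs of Theorems 1 and 2

By (1) we may take $\lambda=1$. Write $f_\gamma=f_{\gamma,1}$.

**Proof of Theorem 1.** In Case I we have $\mathcal D^{\rm D}_\gamma=\int e_{f_\gamma,\Omega}$. Propositions 6 and 8(b) give
$$\mathcal D^{\rm D}_\gamma\ge(c-[f_\gamma-f_1])\,Q\ge\tfrac c2P$$
for all $\gamma$ in a neighbourhood of $1$ that depends only on $d$.

For the Neumann problem we use Case II. We have
$$\langle v,(H_\Omega^{\rm N}+1)^{-1}v\rangle=\sup_{u\in H^1(\Omega)}\big(2\operatorname{Re}\langle v,u\rangle-\|u\|_{H^1(\Omega)}^2\big).$$
Testing with restrictions of functions in $H^1(\mathbb R^d)$ shows that
$$(H^{\rm N}_\Omega+1)^{-1}\ge1_\Omega(H_0+1)^{-1}1_\Omega\ge B .$$
By the min-max principle, $n(E):=N^{\rm N}(E)-\#\{j:E_j<E\}$ is nonnegative for $E\le1$. For $\gamma\le1$ it follows that
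$$\mathcal D_\gamma^{\rm N}+\int e_{f_\gamma,\Omega}=\gamma\int_0^1(1-E)^{\gamma-1}n(E)\,dE\ \ge\ \gamma\int_0^1n(E)\,dE=\gamma\Big(\mathcal D_1^{\rm N}+\int e_{f_1,\Omega}\Big).$$
Hence $\mathcal D^{\rm N}_\gamma\ge(\gamma c-[f_\gamma-\gamma f_1])P\ge\frac c2P$ when $\gamma\le1$ is close enough to $1$.

Lemma 5 now proves the theorem for one exponent $\gamma_d<1$. Identity (2) with $\beta=\gamma_d$ gives all larger exponents. ∎

**Proof of Theorem 2.** The upper bound is Proposition 8(b). For $\gamma_d^*<\gamma\le1$, choose $\beta<\gamma$ for which $\mathcal D^{\rm D}_\beta$ is always nonnegative. Since $(1-E)^{\gamma-\beta-1}\ge(1-E)^{-\beta}$, identity (2) gives $\mathcal D^{\rm D}_\gamma\ge c\,\mathcal D^{\rm D}_1\ge c'Q$. For $\gamma>1$, use (2) with $\beta=1$. Here $\mathcal D^{\rm D}_1(\Omega,E)\ge cE^{1+d/2}Q$ for $E\le1$, by Proposition 6, (1) and the monotonicity of $Q_\Omega(t)$. ∎

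## 5. The limit shape

Fix $\gamma>\gamma_d^*$. Put $F(\Omega)=\mathcal D^{\rm D}_\gamma(\Omega,1)$ and $F(\emptyset)=0$. By Theorem 2,
$$cQ\le F\le CQ.\tag{11}$$
Let $m(V)=\inf_{|\Omega|=V}F(\Omega)$. Let $\underline\sigma$ and $\overline\sigma$ be the lower and upper limits of $m(V)/(\kappa V^{1-1/d})$ as $V\to\infty$.

Lemma 5 gives $\underline\sigma>0$. The expansion $\mathcal D^{\rm D}_\gamma(\mathbb B,\lambda)\sim\frac14L_{\gamma,d-1}\kappa\lambda^{\gamma+(d-1)/2}$ from [5, Theorem 1.1] gives $\overline\sigma\le\frac14L_{\gamma,d-1}$. Define
$$\sigma=\overline\sigma\quad\text{if }\gamma<\tfrac32,\qquad\sigma=\tfrac14L_{\gamma,d-1}\quad\text{if }\gamma\ge\tfrac32 .$$
Thus $0<\underline\sigma\le\overline\sigma\le\sigma$. We will show that every macroscopic interface costs at least $\sigma$ per unit area, whatever its microstructure.

### 5.1 A local approximation

Fix $\varepsilon\in(0,1)$. Constants may now depend on $\varepsilon$.

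**Lemma 9.** *There are $T\ge1$, a bounded nondecreasing function $\omega\ge0$ with $\omega(0+)=0$, and real densities $e_\Omega$, covariant under rigid motions, such that:*

(i) $(1-\varepsilon)F(\Omega)\le\int e_\Omega\le(1+\varepsilon)F(\Omega)$ *and* $\|e_\Omega\|_1\le CF(\Omega)$;

(ii) $|e_\Omega|\le1_\Omega\,\omega(1-u_\Omega)$;

(iii) $e_\Omega(x)$ *depends only on $\Omega\cap B_T(x)$, and vanishes if $B_T(x)\subset\Omega$.*

*Proof.* We work in Case I. First approximate $f_\gamma$ in $[\,\cdot\,]$ by some $f\in C_c^\infty$. Then approximate $s\mapsto f(s^2)$ in the Schwartz topology by a real even function $\psi$ with compactly supported Fourier transform. Choose $T$ with $\operatorname{supp}\hat\psi\subset[1-T,T-1]$, and put $g(E)=\psi(\sqrt E)$.

Differentiation in $E$ corresponds to the map $\psi\mapsto\psi'(s)/(2s)$, which is continuous on even Schwartz functions. By Proposition 8(c), $[g-f_\gamma]$ can therefore be made arbitrarily small. Set $e_\Omega=e_{g,\Omega}$. Then (i) follows from (11).

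For $x\in\Omega$, the measure $\rho_{\Omega,x}=\sum_j|v_j(x)|^2\delta_{E_j}$ has Laplace transform $p_t^\Omega(x,x)\le p_t(0)$. So $\rho_{\Omega,x}([0,E])\le CE^{d/2}$, and $e_\Omega$ is uniformly bounded. Suppose $u_{\Omega_n}(x_n)\to1$. By (3), every vague limit of $\rho_{\Omega_n,x_n}$ has Laplace transform $p_t(0)$ for $t\le2$, so it is the free spectral measure. Since $g$ decays rapidly, $e_{\Omega_n}(x_n)\to0$. This proves (ii), with
$$\omega(s)=\sup\{|e_\Omega(x)|:\ \Omega,\ x\in\Omega,\ 1-u_\Omega(x)\le s\}.$$

Finally, $g(H_\Omega^{\rm D})$ is a superposition of the operators $\cos(t\sqrt{H^{\rm D}_\Omega})$ with $|t|\le T-1$. Finite propagation speed holds for the Dirichlet Laplacian on any open set. So for data supported in $B_{1/2}(x)$, these waves stay in $\overline{B}_{T-1/2}(x)$, and they coincide with the Dirichlet waves in $\Omega\cap B_T(x)$. The kernel of $g(H^{\rm D}_\Omega)$ is continuous on $\Omega\times\Omega$, since its eigenfunction series converges uniformly. This proves the locality in (iii). The vanishing follows from locality and (ii), because $u_{B_R(x)}(x)\to1$ as $R\to\infty$. ∎

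By (iii), $e_\Omega$ is also defined for open sets of infinite measure.

### 5.2 A lower bound in a cube

Let $Z$ be an open cube of side $l$, in any orientation. Let $\partial_TZ$ be the open $T$-neighbourhood of $\partial Z$. Call $S$ *admissible* for $Z$ if $S$ is $\emptyset$, $\mathbb R^d$, or an open half-space whose boundary passes through the centre of $Z$ parallel to a face. Put
$$b_{\Omega,S}=\omega(1)1_{\Omega\setminus S}+1_S\,\omega(1-u_\Omega),\qquad\sigma'=(1-\varepsilon)\sigma .$$

**Lemma 10.** *If $l\ge1$ and $S$ is admissible, then*
$$\int_Ze_\Omega\ \ge\ \sigma'\,\mathcal H^{d-1}(Z\cap\partial S)-2\int_{\partial_TZ}b_{\Omega,S}-Cl^{d-2}.$$

*Proof.* The open set
$$\Omega'=(\Omega\cap Z)\cup(S\setminus\overline Z)\cup(\Omega\cap S)$$
equals $\Omega$ in $Z$ and equals $S$ outside $\overline Z$. If $x\notin S$, then $|e_{\Omega'}(x)|\le\omega(1)1_\Omega(x)$. If $B_T(x)\subset S$, then $\Omega'$ agrees in $B_T(x)$ with a superset of $\Omega$, so $|e_{\Omega'}(x)|\le\omega(1-u_\Omega(x))$. The remaining points of $\partial_TZ$ have measure at most $Cl^{d-2}$. Also $e_{\Omega'}=e_\Omega$ on $Z\setminus\partial_TZ$, and $|e_\Omega|\le b_{\Omega,S}$ everywhere. Hence
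$$\mathcal E:=\int_{Z\cup\partial_TZ}e_{\Omega'}\le\int_Ze_\Omega+2\int_{\partial_TZ}b_{\Omega,S}+Cl^{d-2}.$$
It remains to bound $\mathcal E$ from below.

*The case $S=\emptyset$.* Here $\mathcal E=\int e_{\Omega\cap Z}\ge0$.

*The case $S=\mathbb R^d$.* From a cube of large side $t$, remove $n\asymp t^d$ translates of $\overline Z\setminus\Omega$. Keep the translates of $Z$ at distance at least $4T$ from each other and from the boundary. Lemma 9 gives $0\le n\mathcal E+O(t^{d-1})$, so $\mathcal E\ge0$.

*The half-space case.* Let $\mathcal K$ be a bounded open convex polytope. On each facet of $t\mathcal K$, draw a grid of $(d-1)$-cubes of side $l+4T$. Keep the grid cubes at distance greater than $l+4T$ from the hyperplanes of all other facets. Their number is
$$n=\operatorname{Per}(\mathcal K)\big(t/(l+4T)\big)^{d-1}+O(t^{d-2}).$$
At the centre of each, paste a rigid copy of $\Omega'$ restricted to $\overline Z$, with $S$ matched to the supporting half-space of the facet. Call the resulting open set $\Omega_t$.

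The copies of $Z\cup\partial_TZ$ are disjoint, and each contributes $\mathcal E$ to $\int e_{\Omega_t}$. Elsewhere, $e_{\Omega_t}$ vanishes except within distance $T$ of $\partial(t\mathcal K)$. The uncovered part of that layer has measure at most $Cnl^{d-2}+O(t^{d-2})$, with $C$ independent of $\mathcal K$ and $l$. Therefore
$$(1-\varepsilon)F(\Omega_t)\le n(\mathcal E+Cl^{d-2})+O(t^{d-2}).\tag{12}$$

Suppose $\gamma<3/2$, and take $|\mathcal K|=1$. Then $|\Omega_t|=t^d+O(t^{d-1})$. For every large $V$, choose $t=V^{1/d}-O(1)$ with $0\le V-|\Omega_t|=O(t^{d-1})$. Add a disjoint ball of the missing volume $v$. By (4) and (11), it contributes at most $Cv^{1-1/d}=o(t^{d-1})$ to $F$. So $m(V)\le F(\Omega_t)+o(t^{d-1})$, and (12) gives
$$\mathcal E+Cl^{d-2}\ge(1-\varepsilon)\,\overline\sigma\,l^{d-1}\,\kappa/\operatorname{Per}(\mathcal K).$$
Letting $\mathcal K$ tend to $\mathbb B$ finishes this case.

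Suppose $\gamma\ge3/2$. The operator-valued Lieb–Thirring inequality of Laptev–Weidl [16] implies (see [10])
$$\mathcal R^{\rm D}_\gamma(\Omega_t,1)\le L_{\gamma,d-1}\int_{\mathbb R^{d-1}}\mathcal R^{\rm D}_{\beta}(\Omega_t(x'),1)\,dx',\qquad\beta=\gamma+\tfrac{d-1}2,$$
where $\Omega_t(x')\subset\mathbb R$ is the vertical section. Since $L_{\gamma,d-1}L_{\beta,1}=L_{\gamma,d}$, the number $F(\Omega_t)$ is at least $L_{\gamma,d-1}$ times the integral of the one-dimensional deficits of the sections.

These deficits add over intervals. An interval of length $s$ contributes $L_{\beta,1}s-\sum_{j\ge1}(1-\pi^2j^2/s^2)_+^\beta$. This is nonnegative and tends to $\frac12$ as $s\to\infty$.

Take $\mathcal K=(0,h)^{d-1}\times(0,1)$. Outside a set of $x'$ of measure $O(t^{d-2})$, each section over the base contains an interval of length $t/2$. Thus $F(\Omega_t)\ge(\frac12L_{\gamma,d-1}h^{d-1}-o(1))t^{d-1}$. Insert this in (12), let $t\to\infty$, and then let $h\to\infty$. Since $\operatorname{Per}(\mathcal K)\sim2h^{d-1}$, we again obtain $\mathcal E+Cl^{d-2}\ge\sigma'l^{d-1}$. ∎

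### 5.3 Proof of Theorem 3(a)

Let $\Omega_n$ be any sequence with
$$|\Omega_n|=R_n^d\to\infty,\qquad R_n^{1-d}F(\Omega_n)\to\underline\sigma\kappa .\tag{13}$$
Such sequences exist. Put $U_n=R_n^{-1}\Omega_n$. We show that $\underline\sigma=\sigma$, and that a subsequence of translates of $U_n$ converges in measure to $\mathbb B$. The standard facts on sets of finite perimeter used below are in [17].

*Step 1: a nontrivial limit.* Let $w_n$ be a mollification of $1_{U_n}$ at scale $1/R_n$. By (11), $Q(\Omega_n)\le CR_n^{d-1}$. The bound on $\tau$ in Lemma 5 then gives
$$\|w_n-1_{U_n}\|_1\le C/R_n,\qquad\|\nabla w_n\|_1\le C.$$
The Hölder and Sobolev inequalities on unit lattice cubes $Z$ give
$$1-o(1)=\int w_n^{1+1/d}\le C\|w_n\|_{W^{1,1}}\sup_Z\Big(\int_Zw_n\Big)^{1/d}.$$
After translating and passing to a subsequence, $BV$ compactness yields $1_{U_n}\to1_U$ in $L^1_{\rm loc}$. Here $U$ has finite perimeter and $\theta:=|U|\in(0,1]$. The set $U$ does not depend on $\varepsilon$. Since $Q(\Omega_n)=o(R_n^d)$, we also have $u_{\Omega_n}(R_n\cdot)\to1_U$ in $L^1_{\rm loc}$.

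By Lemma 9(i), the measures $R_ne_{\Omega_n}(R_nx)\,dx$ have bounded total variation. Along a further subsequence they converge weak-* to a finite signed measure $\nu$. Let $\mu=|D1_U|$ be the perimeter measure of $U$.

*Step 2: proof that $\nu\ge\sigma'\mu$.* Fix an orientation. Let $Z_s(x)$ be the cube with centre $x$ and side $s$, and put
$$\psi_{x,r}=\frac2r\int_{r/2}^r1_{Z_s(x)}\,ds\in C_c(\mathbb R^d).$$
Let $S$ be admissible for these cubes. Apply Lemma 10 to $R_nZ_s(x)$ and $R_nS$, divide by $R_n^{d-1}$, and average over $s\in(r/2,r)$.

A given point lies in $\partial_T(R_nZ_s(x))$ only for a set of $s$ of length at most $4T/R_n$. The functions $b_{\Omega_n,R_nS}(R_n\cdot)$ are uniformly bounded, and they tend to zero locally in measure outside $U\triangle S$. Letting $n\to\infty$ gives
$$\int\psi_{x,r}\,d\nu\ \ge\ \sigma'\int_{\partial S}\psi_{x,r}\,d\mathcal H^{d-1}-\frac Cr\,|Z_{2r}(x)\cap(U\triangle S)|.\tag{14}$$

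First take the better of $S=\emptyset$ and $S=\mathbb R^d$. The Poincaré inequality in $BV$ gives $\int\psi_{x,r}\,d\nu\ge-C\mu(Z_{2r}(x))$. Multiply by $r^{-d}\phi(x)$, where $0\le\phi\in C_c$, integrate in $x$, and let $r\to0$. This gives $\nu\ge-C\mu$. So the part of $\nu$ that is singular with respect to $\mu$ is nonnegative.

Let $h$ be the density of the absolutely continuous part. At $\mu$-almost every $x$, the differentiation theorem gives
$$|\nu-h(x)\mu|(B_r(x))=o(\mu(B_r(x)))=o(r^{d-1}).$$
At $\mu$-almost every $x$, De Giorgi's blow-up theorem also provides a half-space $S$ with $x\in\partial S$ such that, for cubes aligned with $S$,
$$|Z_{2r}(x)\cap(U\triangle S)|=o(r^d),\qquad\int\psi_{x,r}\,d\mu=\int_{\partial S}\psi_{x,r}\,d\mathcal H^{d-1}+o(r^{d-1}).$$
The last integral is a positive constant times $r^{d-1}$. So (14) gives $h(x)\ge\sigma'$, and hence $\nu\ge\sigma'\mu$.

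*Step 3: no volume escapes.* Let $Z_s=Z_s(0)$ and $\Omega_{n,s}=\Omega_n\setminus R_n\overline{Z_s}$. By Lemma 9,
$$(1+\varepsilon)F(\Omega_n)\ge\int_{R_nZ_s}e_{\Omega_n}+(1-\varepsilon)F(\Omega_{n,s})-C|\Omega_n\cap\partial_T(R_nZ_s)| .$$
Uniformly for $s\le r$, we have $|\Omega_{n,s}|\ge(1-\theta-o(1))R_n^d$. By the definition of $\underline\sigma$, and since $F\ge0$,
$$F(\Omega_{n,s})\ge\big(\underline\sigma\kappa(1-\theta)^{1-1/d}-o(1)\big)R_n^{d-1}.$$
Average over $s\in(r/2,r)$, divide by $R_n^{d-1}$, and let $n\to\infty$. This gives
$$(1+\varepsilon)\underline\sigma\kappa\ge\int\psi_{0,r}\,d\nu+(1-\varepsilon)\underline\sigma\kappa(1-\theta)^{1-1/d}-C/r .$$
Use Step 2, let $r\to\infty$, and then let $\varepsilon\to0$. With the isoperimetric inequality we obtain
$$\underline\sigma\kappa\ \ge\ \sigma\operatorname{Per}(U)+\underline\sigma\kappa(1-\theta)^{1-1/d}\ \ge\ \underline\sigma\kappa\big(\theta^{1-1/d}+(1-\theta)^{1-1/d}\big).$$
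Since $\theta>0$, this forces $\theta=1$, $\sigma=\underline\sigma$ and $\operatorname{Per}(U)=\kappa$. So $U$ is a ball. Since $|U_n|=|U|$, local convergence implies $|U_n\triangle U|\to0$.

We have shown that $m(V)\sim\sigma\kappa V^{1-1/d}$. By (1), this is the stated expansion of $M_\gamma$, with $\sigma_\gamma=\sigma$. After dilation by $\sqrt{\lambda_n}$, every subsequence of an almost maximizing sequence therefore satisfies (13). Hence $\mathcal A(\Omega_n)\to0$ along the whole almost maximizing sequence. ∎

### 5.4 Proof of Theorem 3(b)

Let $0<\gamma<\gamma_d^*$. By scaling and exhaustion, there are $\delta>0$ and a bounded $\Omega_0$ with $\mathcal R^{\rm D}_\gamma(\Omega_0,1)>(1+2\delta)L_{\gamma,d}|\Omega_0|$. Disjoint copies of $\lambda^{-1/2}\Omega_0$ show that $M_\gamma(\lambda)\ge(1+\delta)L_{\gamma,d}\lambda^{\gamma+d/2}$ for large $\lambda$.

If $|\Omega_n\triangle\mathbb B|\to0$ and $\lambda_n\to\infty$, then
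$$Q_{\Omega_n\cup\mathbb B}(1/\lambda_n)\le Q_{\mathbb B}(1/\lambda_n)+|\Omega_n\setminus\mathbb B|\to0.$$
Domain monotonicity and Theorem 2 give $\mathcal R^{\rm D}_\gamma(\Omega_n,\lambda_n)\le(L_{\gamma,d}+o(1))\lambda_n^{\gamma+d/2}$. So the sequence is not almost maximizing. ∎

## 6. Proof of Corollary 4

Let $|\Omega|=1$, $\Lambda=\Lambda_k$ and $\Phi(\lambda)=k\lambda-L_{1,d}\lambda^{1+d/2}$. The maximum of $\Phi$ is $\Phi(\Lambda)=\frac d{d+2}k\Lambda$. We have
$$S_k(\Omega)=\max_{\lambda>0}\big(k\lambda-\mathcal R_1^{\rm D}(\Omega,\lambda)\big)=\max_{\lambda>0}\big(\Phi(\lambda)+\mathcal D^{\rm D}_1(\Omega,\lambda)\big)\ge\Phi(\Lambda)+\mathcal D_1^{\rm D}(\Omega,\Lambda).\tag{15}$$
Theorem 1 gives the first claim. Theorem 3 gives the lower bound in the expansion of the infimum.

For the upper bound, let $(\Omega_k,\Lambda_k)$ be almost maximizing for $\gamma=1$. By (11), $Q(\sqrt\Lambda\,\Omega_k)=O(\Lambda^{(d-1)/2})$. For $\frac12\le t\le\frac32$ it follows that
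$$|\mathcal D_1^{\rm D}(\Omega_k,t\Lambda)-\mathcal D_1^{\rm D}(\Omega_k,\Lambda)|\le C\,[f_{1,t}-f_{1,1}]\,\Lambda^{(d+1)/2}.\tag{16}$$
Consider the concave functions $t\mapsto\Lambda^{-1-d/2}(kt\Lambda-\mathcal R^{\rm D}_1(\Omega_k,t\Lambda))$. By (16), they converge uniformly on $[\frac12,\frac32]$ to $L_{1,d}\big((1+\frac d2)t-t^{1+d/2}\big)$, which has a strict maximum at $t=1$. So their maximizers $t_k$ tend to $1$. By (16) and Proposition 8(b),
$$S_k(\Omega_k)\le\Phi(\Lambda)+\mathcal D_1^{\rm D}(\Omega_k,t_k\Lambda)=\Phi(\Lambda)+(\sigma_1\kappa+o(1))\Lambda^{(d+1)/2}.$$
This proves the expansion.

Finally, by (15) and this expansion, sets that minimize $S_k$ up to $o(k^{1+1/d})$ are almost maximizing for $\mathcal R^{\rm D}_1(\cdot,\Lambda_k)$. Theorem 3(a) applies to them. ∎
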